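\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EM}{\mathbf{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Erdos}{Erd\H{o}s}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Infinite sumsets with a prescribed number of prime factors]{Infinite sumsets in the integers with a prescribed number of prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kra, Moreira, Richter and Robertson proved that a set of positive density contains a sum of $k$ infinite sets for every $k$, and raised the problem of finding infinite sumsets in natural sets of density zero. We solve this problem for the sets $\{n:\Omega(n)=f(n)\}$, where $\Omega$ counts prime factors and $f$ is any nondecreasing unbounded function. Such a set contains a sum of two infinite sets if and only if $\liminf f(n)/\log n=0$. In that case, for every $k$, it contains all sums of $k$ distinct elements of some infinite set. In particular, this holds for the integers $n$ with exactly $\lfloor\log\log n\rfloor$ prime factors. The proof is unconditional. It constructs \Erdos{} progressions from sieve measures that need not be shift invariant.
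\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{MRR}, Moreira, Richter and Robertson confirmed a conjecture of \Erdos{} by finding a sum $B+C$ of two infinite sets inside every subset of $\N$ of positive upper Banach density. Together with Kra, they went on to find sums of any number of infinite sets \cite{KMRR1}, shifts of the pairwise sums of one infinite set \cite{KMRR2}, and shifts of its sums of at most $k$ distinct elements \cite{KMRR3}.

Which arithmetically defined sets of density zero contain such patterns? This problem is the subject of \cite[Section 4]{survey}. For the primes, Granville \cite{Granville} obtained $B+C$ from the prime tuples conjecture. Unconditionally, Tao and Ziegler \cite{TZ} used Maynard's sieve \cite{Maynard} to find increasing sequences such that $b_i+c_j$ is prime whenever $i<j$, which is half of a sumset. Li and Su \cite{LS} answered further questions from \cite{survey}, concerning ordered sums in shifted primes and random sets among other things.

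Here we treat the sets obtained by prescribing the number of prime factors. Let $\Omega(n)$ and $\omega(n)$ count the prime factors of $n$ with and without multiplicity. The basic example is
\[
A_{\mathrm{HR}}=\{n\geq3:\Omega(n)=\lfloor\log\log n\rfloor\},
\]
the set on which $\Omega$ equals its Hardy--Ramanujan normal order. It has density zero by the \Erdos--Kac theorem \cite{EK}. One expects it to contain arbitrarily long intervals, but we know of no proof that its upper Banach density is positive, so the density theorems cannot be applied. To our knowledge it was not known to contain any sum of two infinite sets.

We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. For $B\subset\N$ and $k\in\N$, let
\[
B^{\oplus k}=\{b_1+\dots+b_k: b_1,\dots,b_k\in B\text{ distinct}\}.
\]

\begin{defn}\label{def:adm}
Let $g\in\{\Omega,\omega\}$ and let $f:\N\to\N_0$ be nondecreasing and unbounded. Put
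\[
A_g(f)=\{n\in\N:g(n)=f(n)\}.
\]
Set $c_\Omega(t)=t$ and $c_\omega(t)=t\log(t+2)$. We call $f$ \emph{admissible for $g$} if
\[
\liminf_{n\to\infty}\frac{c_g(f(n))}{\log n}=0.
\]
\end{defn}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $g\in\{\Omega,\omega\}$ and let $f$ be admissible for $g$. For every $k\in\N$ there is an infinite set $B\subset\N$ such that
\[
B^{\oplus k}\subset A_g(f).
\]
\end{theorem}

No shift is needed, and $f$ may tend to infinity as slowly as we like. For very slowly growing $f$, the set $A_g(f)$ is barely denser than the primes. For $\Omega$, the growth condition cannot be weakened, and we obtain a classification.

\begin{theorem}\label{thm:class}
Let $f:\N\to\N_0$ be nondecreasing and unbounded. The following are equivalent.
\begin{enumerate}
\item[(i)] $\liminf_{n\to\infty}f(n)/\log n=0$.
\item[(ii)] For every $k\in\N$ there is an infinite $B\subset\N$ with $B^{\oplus k}\subset A_\Omega(f)$.
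\item[(iii)] There are infinite $B,C\subset\N$ with $B+C\subset A_\Omega(f)$.
\end{enumerate}
\end{theorem}

\subsection{More sumsets and open questions}

Theorem~\ref{thm:main} yields the pattern of \cite{KMRR1}, and also the pattern of \cite{KMRR2} if the shift is allowed to be negative.

\begin{corollary}\label{cor:patterns}
Let $A=A_g(f)$ with $f$ admissible for $g$, for example $A=A_{\mathrm{HR}}$, and let $k\geq2$.
\begin{enumerate}
\item[(i)] There are infinite sets $B_1,\dots,B_k\subset\N$ with $B_1+\dots+B_k\subset A$.
\item[(ii)] There are an infinite set $B\subset A$ and $t_2,\dots,t_k\in\Z$ such that $B^{\oplus l}+t_l\subset A$ for $2\leq l\leq k$.
\end{enumerate}
\end{corollary}

Our method has two limitations. It does not place sums of all lengths up to $k$ in a single translate of $A$, as \cite{KMRR3} does for dense sets. It also needs $f$ to be unbounded. We therefore leave the following questions open.

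\begin{question}
Is there an infinite set all of whose nonempty finite sums lie in $A_{\mathrm{HR}}$?
\end{question}

\begin{question}
Is there a constant $r$ such that $\{n:\Omega(n)=r\}$ contains a sum of three infinite sets?
\end{question}

\subsection{Proof ideas}

We encode the factorizations of the integers in a symbolic sequence $a$ and look for an \emph{\Erdos{} progression} starting at $a$, a notion from \cite{KMRR2,KMRR3}. In those papers the progression comes from an invariant measure and its structured factors. We have no useful invariant measure. We work instead with measures whose low moments agree exactly with those of a fixed array of independent random variables.

The first such measure comes from a sieve on $n,n+1,n+2,\dots$, in which the levels given to the shifts have a small sum. Sieves with this feature appear in \cite{TZ,TT}. We treat the primes in blocks, as in the Brun--Hooley sieve \cite{FH}. However, we ask for the \emph{expected} number of prime factors from each block, rather than for none. Imposing this condition again on a bounded window at distance $y$ from $n$ then costs only a factor $y^{o(1)}$.

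A second moment argument now shows that the orbit of a typical point produces a new measure of the same kind, with fewer known moments. Repeating this step builds the progression one point at a time. Li and Su \cite{LS} likewise construct \Erdos{} cubes in dense sets by successive choices of typical points, and Radi\'c \cite{Radic} obtains sumsets in dense sets from uniformity hypotheses.

The result is a set $B$ such that $g-f$ equals a constant $\delta\leq0$ on $B^{\oplus k}$. The sieve does not determine $\delta$, or even its parity. We correct it afterwards by multiplying $B$ by $|\delta|$ primes. Adjusting the number of prime factors with auxiliary multipliers is familiar from work on consecutive integers \cite{HB,GGPY}.

\section{Preliminaries}

Until the end of Section~\ref{sec:corr}, we fix $k\in\N$, $g\in\{\Omega,\omega\}$ and a function $f$ admissible for $g$.

\smallskip\noindent
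\textbf{Intervals on which $f$ is constant:} We work at the scales given by the next lemma.

\begin{lemma}\label{lem:plateau}
For every integer $m\geq2$ and every $\eta>0$, there are arbitrarily large $X\in\N$ such that $f$ is constant on $[X,mX]$ and $c_g(f(X))\leq\eta\log X$.
\end{lemma}

\begin{proof}
Let $\eta'=\min\{\eta/2,1/(4\log m)\}$, and take a large $n$ with $c_g(f(n))\leq\eta'\log n$. Put $I=\lfloor\log n/(3\log m)\rfloor$ and $X_i=m^i\lceil\sqrt n\rceil$. Then $X_I\leq n$ and $f(n)\leq c_g(f(n))<I$. By monotonicity, $f(X_i)=f(X_{i+1})$ for some $0\leq i<I$. Also $c_g(f(X_i))\leq\eta'\log n\leq\eta\log X_i$.
\end{proof}

\noindent
\textbf{Prescribing small prime factors:} These are fixed by a congruence.

\begin{lemma}\label{lem:crt}
Let $F\geq m\geq2$ be integers. There is a residue class $\mathcal C$ modulo some multiple $Q$ of $m!$ with the following properties.
\begin{enumerate}
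\item[(i)] Every $n\in\mathcal C$ satisfies $n\equiv1\pmod{m!}$.
\item[(ii)] For positive $n\in\mathcal C$ and $0\leq h<m$, the primes dividing $Q$ contribute exactly $F$ to $g(n+h)$.
\item[(iii)] $\log Q\ll_m c_g(F)$, and all prime factors of $Q$ are $O_m(F^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Require $n\equiv1\pmod{(m!)^2}$. Then each prime $p\leq m$ divides $n+h$ and $h+1$ to the same power. Put $F_h=F-g(h+1)\geq1$.

If $g=\Omega$, let $p_0,\dots,p_{m-1}$ be the first $m$ primes above $m$, and require $n+h\equiv p_h^{F_h}\pmod{p_h^{F_h+1}}$. If $g=\omega$, choose disjoint sets of sizes $F_0,\dots,F_{m-1}$ among the first $mF$ primes above $m$, and require $n+h$ to be divisible by the primes of the $h$-th set.

A prime above $m$ divides at most one of the numbers $n+h$, so the Chinese remainder theorem gives (i) and (ii). Part (iii) holds because the $i$-th prime is $O(i^2)$.
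\end{proof}

\noindent
\textbf{The fundamental lemma of the sieve:} Apart from Mertens' theorems, this is our only input from analytic number theory.

\begin{theorem}[see {\cite[Section 6.5]{FI}}]\label{thm:FL}
Let $m\in\N$, let $z\geq2$, and let $s$ be sufficiently large in terms of $m$. Let $\mathcal P$ be a set of primes in $(m,z]$, and forbid $m$ residue classes modulo each $p\in\mathcal P$. In any interval of length $L$, the number of integers avoiding all the forbidden classes is
\[
\big(1+O_m(e^{-s})\big)L\prod_{p\in\mathcal P}\Big(1-\frac mp\Big)+O(z^{2s}).
\]
\end{theorem}

This is the fundamental lemma in dimension $m$ with level $z^s$. The remainder belonging to a modulus $d$ is at most $m^{\omega(d)}\leq d$, which accounts for the last term.

\smallskip\noindent
\textbf{Polynomial weights for Poisson variables:} Let $\pi_j$ be the law of $N-j$, where $N$ is a Poisson variable of mean $j\in\N$. We need a polynomial substitute for conditioning on $N=j$. Put $K=2^{21}$ and define
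\begin{equation}\label{eq:w}
P_j(t)=\prod_{\substack{0\leq i\leq Kj\\ i\neq j}}\Big(\frac{t-i}{j-i}\Big)^2,
\qquad
w_j(t)=\frac{P_j(t+j)}{\E P_j(N)}.
\end{equation}
Thus $w_j$ is a nonnegative polynomial of degree $2Kj$, and $w_j\pi_j$ is a probability measure with all moments finite.

\begin{lemma}\label{lem:w}
For every $j\in\N$,
\[
w_j(0)=\frac1{\E P_j(N)}\leq3j,\qquad
\int w_j^4\,d\pi_j\leq(4j)^4,\qquad
\int t^2w_j(t)\,d\pi_j(t)\leq3je^{-10j}.
\]
\end{lemma}

\begin{proof}
Let $M=Kj$. On $\{0,\dots,M\}$ the polynomial $P_j$ is the indicator of $\{j\}$. Hence $\E P_j(N)\geq e^{-j}j^j/j!\geq1/(3j)$. For integers $t>M$,
\[
P_j(t)\leq\binom tM^2\binom Mj^2\leq16^t.
\]
So on $\{N>M\}$ both $P_j(N)^4$ and $(N-j)^2P_j(N)$ are at most $2^{18N}$. The remaining claims follow from
\[
\E\big[2^{18N}\mathbf 1_{N>M}\big]\leq2^{-M}\,\E\,2^{19N}\leq2^{-M}e^{2^{19}j}\leq e^{-10j}.\qedhere
\]
\end{proof}

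\section{Reduction of Theorem~\ref{thm:main} to dynamical statements}

\subsection{A symbolic space and a correspondence principle}

For $h\in\N_0$ and $j\in\N$, put
\[
\kappa(h)=1+\big\lfloor(\log(h+1))^{2/3}\big\rfloor,
\qquad
\epsilon_j=\frac2r\,e^{-j(j-1)/2},
\]
where $r\in\N$ is fixed so large that
\begin{equation}\label{eq:budget}
\sum_{h\geq0}\ \sum_{j\geq\kappa(h)}2Kj\,\epsilon_j\leq4^{-k}.
\end{equation}
This is possible because at most $\exp(j^{3/2})$ values of $h$ satisfy $\kappa(h)\leq j$. Note that $\log(\epsilon_j/\epsilon_{j+1})=j$ and $2\epsilon_j\leq4^{-k}$.

Let $\Sigma$ be the countable set of pairs $(\delta,\xi)$, where $\delta\in\Z$ and $\xi=(\xi_j)_{j\in\N}$ is a finitely supported integer sequence, such that
\begin{equation}\label{eq:Sigma}
-j\leq\xi_j\leq\frac2{\epsilon_{j+1}}\quad\text{for all }j,
\qquad
-r\leq\delta-\sum_j\xi_j\leq0.
\end{equation}
For an integer $n$ near a scale $X$, the entry $\delta$ will be $g(n)-f(X)$, and $\xi_j+j$ will count the prime factors of $n$ in $(X^{\epsilon_{j+1}},X^{\epsilon_j}]$.

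Add a blank symbol $*$, and give $\X=(\Sigma\cup\{*\})^{\N_0}$ the product of the discrete topologies. Let $T$ be the left shift. For $x\in\X$, let $x[y,y+H)$ be the word $(x(y),\dots,x(y+H-1))$. Coordinates in $\Sigma^H$ are indexed by $0\leq h<H$, and $\Sigma^\infty$ means $\Sigma^{\N_0}$. If $\nu$ is a measure on $\Sigma^H$ and $v$ is a finite word of length at most $H$, then $\nu[v]$ denotes the measure of the set of sequences beginning with $v$.

Let $\xi_{j,h}$ be the function that reads $\xi_j$ from the symbol at position $h$. The \emph{level} of a monomial $\prod\xi_{j,h}^{u_{j,h}}$ is $\sum u_{j,h}\epsilon_j$. The level of a polynomial is the largest level of its monomials. There are countably many monomials, the constant $1$ included, and each is bounded on $\Sigma^\infty$ by \eqref{eq:Sigma}.

We compare these functions with a \emph{model}, in which the $\xi_{j,h}$ are independent random variables with laws
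\[
\pi_j\quad\text{if }j<\kappa(h),\qquad w_j\pi_j\quad\text{if }j\geq\kappa(h).
\]
Expectation in the model is denoted by $\EM$.

\begin{defn}
Let $H\in\N\cup\{\infty\}$. A probability measure $\nu$ on $\Sigma^H$ is \emph{$\theta$-regular} if $\int\Phi\,d\nu=\EM\Phi$ for every polynomial $\Phi$ of level at most $\theta$ in the variables $\xi_{j,h}$ with $h<H$.
\end{defn}

\begin{defn}
A set $Y\subset\N$ is \emph{ample} if
\[
\limsup_{t\to\infty}\frac{\log|Y\cap[1,t]|}{\log t}=1.
\]
A measure $\nu$ on $\Sigma^H$ is \emph{visible from $x\in\X$ along $Y$} if, for every finite word $v$ with $\nu[v]>0$, the set $\{y\in Y:x[y,y+|v|)=v\}$ is ample.
\end{defn}

The following theorem is proved in Section~\ref{sec:corr}.

\begin{theorem}[Correspondence principle]\label{thm:corr}
There are a point $a\in\X$, positive integers $X_m$ with $X_{m+1}>mX_m$, and sets $S_m\subset(X_m,2X_m]$, for $m\geq10$, with the following properties.
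\begin{enumerate}
\item[(i)] $f$ is constant on $[X_m,mX_m]$, and all elements of $S_m$ are congruent to $1$ modulo $m!$.
\item[(ii)] If $a(n)=(\delta,\xi)\in\Sigma$, then $n\in(X_m,3X_m]$ for some $m$, and $g(n)=f(X_m)+\delta$.
\item[(iii)] Some $\frac14$-regular measure on $\Sigma^\infty$ is visible from $a$ along $S=\bigcup_mS_m$.
\end{enumerate}
\end{theorem}

\subsection{\Erdos{} progressions}

The next definition and lemma adapt those of \cite{KMRR2,KMRR3} to the space $\X$.

\begin{defn}
A tuple $(x_0,\dots,x_k)\in\X^{k+1}$ is an \emph{\Erdos{} progression along $S\subset\N$} if there are $y_1<y_2<\cdots$ in $S$ such that $T^{y_n}x_i\to x_{i+1}$ for all $0\leq i<k$.
\end{defn}

Equivalently, for every $H\in\N$ there are infinitely many $y\in S$ with
\begin{equation}\label{eq:EP}
x_i[y,y+H)=x_{i+1}[0,H)\qquad(0\leq i<k).
\end{equation}

\begin{lemma}\label{lem:sumset}
If $(x_0,\dots,x_k)$ is an \Erdos{} progression along $S$, then there is an infinite $B\subset S$ such that $x_0(n)=x_k(0)$ for all $n\in B^{\oplus k}$.
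\end{lemma}

\begin{proof}
Choose $b_1<b_2<\cdots$ in $S$ so that $y=b_i$ satisfies \eqref{eq:EP} with $H=1+b_1+\dots+b_{i-1}$. For $i_1<\dots<i_k$, removing the largest summand repeatedly gives
\[
x_0(b_{i_1}+\dots+b_{i_k})=x_1(b_{i_1}+\dots+b_{i_{k-1}})=\dots=x_k(0).\qedhere
\]
\end{proof}

\begin{theorem}[Dynamical statement]\label{thm:dyn}
Let $a\in\X$ and $S\subset\N$, and suppose that a $\frac14$-regular measure on $\Sigma^\infty$ is visible from $a$ along $S$. Then there is an \Erdos{} progression $(a,x_1,\dots,x_k)$ along $S$ such that $x_k(0)=(\delta,0)$ for some $\delta\leq0$.
\end{theorem}

\begin{proof}[Proof that Theorems \ref{thm:corr} and \ref{thm:dyn} imply Theorem \ref{thm:main}]
Take $a$ and $S$ from Theorem~\ref{thm:corr}. By Theorem~\ref{thm:dyn} and Lemma~\ref{lem:sumset}, there are an infinite $B\subset S$ and an integer $\delta\leq0$ such that $a(n)=(\delta,0)$ on $B^{\oplus k}$. Let $q$ be a product of $|\delta|$ distinct primes larger than $k$. After deleting finitely many elements, we may assume that $B$ meets only the sets $S_m$ with $m\geq3q$.

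Let $n\in B^{\oplus k}$. Every element of $B$ is $1$ modulo $q$, so $n\equiv k\pmod q$ and $n$ is coprime to $q$. By Theorem~\ref{thm:corr}(ii), we have $n\in(X_m,3X_m]$ and $g(n)=f(X_m)+\delta$ for some $m$. Necessarily $m\geq3q$, so $qn\in[X_m,mX_m]$. Therefore
\[
g(qn)=g(n)+|\delta|=f(X_m)=f(qn).
\]
Thus the set $\{qb:b\in B\}$ has the required property.
\end{proof}

\section{Measures on \Erdos{} progressions and the proof of Theorem~\ref{thm:dyn}}

\subsection{Limits of regular measures}

Since $\Sigma$ is infinite, we must prevent mass from escaping. For this we use the functions
\[
V_h=\sum_{j\geq1}j\,\xi_{j,h}^2\qquad(h\in\N_0).
\]
Lemma~\ref{lem:w} gives $\EM V_h<\infty$. As $\kappa(0)=1$, it also gives $\EM V_0\leq\sum_j3j^2e^{-10j}<\frac12$. Each $\xi_{j,h}^2$ has level at most $4^{-k}$. By monotone convergence, every $4^{-k}$-regular measure $\nu$ on $\Sigma^H$ therefore satisfies
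\begin{equation}\label{eq:V}
\int V_h\,d\nu=\EM V_h\quad(h<H),
\qquad\text{and hence}\qquad
\nu(V_0=0)>\tfrac12.
\end{equation}

\begin{lemma}\label{lem:compact}
Let $H\in\N\cup\{\infty\}$, and let $\mu_m$ be finite measures on $\Sigma^{H_m}$, where $H_m\to H$. Suppose that
\begin{enumerate}
\item[(i)] $\int\Phi\,d\mu_m\to\EM\Phi$ for every monomial $\Phi$ of level at most $\theta$ in the variables $\xi_{j,h}$ with $h<H$;
\item[(ii)] $\limsup_m\int V_h\,d\mu_m<\infty$ for every $h<H$.
\end{enumerate}
Then there are a $\theta$-regular measure $\nu$ on $\Sigma^H$ and a subsequence along which $\mu_m[v]\to\nu[v]$ for all finite words $v$ of length at most $H$.
\end{lemma}

\begin{proof}
Taking $\Phi=1$ shows that the total masses tend to $1$. By \eqref{eq:Sigma}, for each $R$ only finitely many symbols satisfy $\sum_jj\xi_j^2\leq R$. So by (ii), for each finite $L\leq H$, the projections of the $\mu_m$ to the countable set $\Sigma^L$ are tight.

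Along a diagonal subsequence these projections converge in total variation for every $L$. The limits are consistent probability measures and define $\nu$. Monomials are bounded and depend on finitely many positions, so (i) shows that $\nu$ is $\theta$-regular.
\end{proof}

\subsection{Regular measures along the orbit of a typical point}

The following proposition is the main step.

\begin{proposition}\label{prop:step}
Let $\theta\geq4^{-k}$ and let $\nu$ be a $4\theta$-regular measure on $\Sigma^\infty$. Let $Y\subset\N$ be ample and let $H\in\N$. Then, for $\nu$-almost every $x$, some $\theta$-regular measure on $\Sigma^H$ is visible from $x$ along $Y$.
\end{proposition}

\begin{proof}
Choose $t_m\geq2^m$ such that the sets $Y_m=Y\cap[1,t_m]$ are nonempty and $|Y_m|=t_m^{1-o(1)}$. Put $L_m=\kappa(t_m+H)$. Since $L_m=O((\log t_m)^{2/3})$,
\begin{equation}\label{eq:cost}
(4L_m)^{HL_m}=t_m^{o(1)}.
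\end{equation}
For $y\in\N$ define the nonnegative polynomial
\[
W_y=\prod_{h<H}\ \prod_{\kappa(h)\leq j<\kappa(y+h)}w_j(\xi_{j,y+h}).
\]
By \eqref{eq:budget}, its level is at most $4^{-k}$.

In the model, all variables occurring in $W_y$ have their unweighted laws $\pi_j$. Weighting the model by $W_y$ preserves independence and gives $\xi_{j,y+h}$ the model law of $\xi_{j,h}$, for all $j$ and all $h<H$. Hence
\begin{equation}\label{eq:tilt}
\EM\big[W_y\cdot(\Phi\circ T^y)\big]=\EM\Phi
\end{equation}
for every polynomial $\Phi$ in the variables with $h<H$.

For $x\in\Sigma^\infty$, define a finite measure $\rho_m^x$ on $\Sigma^H$ by
\[
\rho_m^x[v]=\frac1{|Y_m|}\sum_{\substack{y\in Y_m\\ x[y,y+H)=v}}W_y(x)\qquad(v\in\Sigma^H).
\]

\textbf{Step 1: convergence of moments.} Let $\Phi$ be a monomial of level at most $\theta$ in the variables with $h<H$. Put $Z_y=W_y\cdot(\Phi\circ T^y)$. Each product $Z_yZ_{y'}$ has level at most $2(4^{-k}+\theta)\leq4\theta$. Regularity of $\nu$ therefore gives
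\[
\int\Big(\int\Phi\,d\rho_m^x-\EM\Phi\Big)^2d\nu(x)
=\EM\Big(\frac1{|Y_m|}\sum_{y\in Y_m}Z_y-\EM\Phi\Big)^2.
\]
In the model, each $Z_y$ has mean $\EM\Phi$ by \eqref{eq:tilt}, and $Z_y$ and $Z_{y'}$ are independent when $|y-y'|\geq H$. So the right side is at most
\[
\frac{2H}{|Y_m|}\max_{y\in Y_m}\EM Z_y^2
\leq\frac{2H}{|Y_m|}\max_{y\in Y_m}\big(\EM W_y^4\big)^{1/2}\big(\EM(\Phi\circ T^y)^4\big)^{1/2}.
\]
The last factor is bounded in $y$, because each of the finitely many variables involved has one of two laws. By Lemma~\ref{lem:w}, $\EM W_y^4\leq(4L_m)^{4HL_m}$. By \eqref{eq:cost} the whole expression is at most $t_m^{-1+o(1)}$, which is summable in $m$. Thus for almost every $x$ we have $\int\Phi\,d\rho_m^x\to\EM\Phi$, simultaneously for all these monomials.

\textbf{Step 2: passing to a limit.} Let $V=\sum_{h<H}V_h$. Regularity, \eqref{eq:tilt} and monotone convergence give
\[
\iint V\,d\rho_m^x\,d\nu(x)=\EM V<\infty.
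\]
By Fatou's lemma, for almost every $x$ the integrals $\int V\,d\rho_m^x$ are bounded along some subsequence. Fix such an $x$ for which the conclusion of Step~1 also holds. By Lemma~\ref{lem:compact}, a further subsequence of $\rho_m^x$ converges to a $\theta$-regular measure $\rho$ on $\Sigma^H$.

\textbf{Step 3: visibility.} Let $v\in\Sigma^H$ with $\rho[v]>0$. Only finitely many of the entries $\xi_{j,h}(v)$ are nonzero, and $w_j(0)\leq3j$. So there is a constant $C_v$ such that
\[
W_y(x)\leq C_v(3L_m)^{HL_m}
\]
whenever $y\in Y_m$ and $x[y,y+H)=v$. Along the subsequence we eventually have $\rho_m^x[v]\geq\rho[v]/2$. By \eqref{eq:cost}, there are then at least $t_m^{1-o(1)}$ such $y$, so these $y$ form an ample set. A shorter word of positive measure extends to some such $v$. Hence $\rho$ is visible from $x$ along $Y$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:dyn}}

Set $x_0=a$. Given points $x_0,\dots,x_{l-1}$ and a word $v\in\Sigma^H$, let $Y_l(v)$ be the set of $y\in S$ such that
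\[
x_i[y,y+H)=x_{i+1}[0,H)\quad(0\leq i<l-1),
\qquad
x_{l-1}[y,y+H)=v.
\]

\noindent\textbf{Claim.} For each $1\leq l\leq k$ there are points $x_1,\dots,x_{l-1}\in\Sigma^\infty$ and a $4^{-l}$-regular measure $\nu_l$ on $\Sigma^\infty$ such that $Y_l(v)$ is ample whenever $\nu_l[v]>0$.

\begin{proof}[Proof of Claim]
For $l=1$ this is the hypothesis of the theorem. Suppose that it holds for some $l<k$.

For each of the countably many words $v$ with $\nu_l[v]>0$, apply Proposition~\ref{prop:step} to $\nu_l$ with $\theta=4^{-l-1}$, $Y=Y_l(v)$ and $H=|v|$. Choose $x_l\in\Sigma^\infty$ outside all the resulting null sets, and such that every initial word $v_H=x_l[0,H)$ has positive measure. The latter condition also holds almost surely.

For each $H$ we then have a $4^{-l-1}$-regular measure $\rho_H$ on $\Sigma^H$ that is visible from $x_l$ along $Y_l(v_H)$. By \eqref{eq:V} and Lemma~\ref{lem:compact}, a subsequence of $(\rho_H)$ converges to a $4^{-l-1}$-regular measure $\nu_{l+1}$ on $\Sigma^\infty$.

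Suppose that $\nu_{l+1}[v]>0$. Then for some $H\geq|v|$ there is a word $v'\in\Sigma^H$ extending $v$ with $\rho_H[v']>0$. The set
\[
\{y\in Y_l(v_H):x_l[y,y+H)=v'\}
\]
is ample and is contained in $Y_{l+1}(v)$. This completes the induction.
\renewcommand\qedsymbol{$\triangle$}
\end{proof}

Take $l=k$. By \eqref{eq:V}, there is $x_k\in\Sigma^\infty$ with $V_0(x_k)=0$, all of whose initial words have positive $\nu_k$-measure. Then $x_k(0)=(\delta,0)$, and $\delta\leq0$ by \eqref{eq:Sigma}. For every $H$, the set $Y_k(x_k[0,H))$ is infinite and its elements satisfy \eqref{eq:EP}. This proves Theorem~\ref{thm:dyn}.\qed

\section{Proof of the correspondence principle}\label{sec:corr}

For $X,J\in\N$, let $\mathcal P_j$ be the set of primes in $(X^{\epsilon_{j+1}},X^{\epsilon_j}]$, and let $N_j(n)$ be the number of primes in $\mathcal P_j$ that divide $n$. Define
\[
\sigma_{X,J}(n)=\big(g(n)-f(X),\,\xi\big),
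\qquad
\xi_j=\begin{cases}N_j(n)-j,&j\leq J,\\0,&j>J.\end{cases}
\]
We first construct an approximately regular measure at a single scale.

\begin{proposition}\label{prop:scale}
For every $m\geq10$ there is $J\geq m$ such that, for infinitely many $X$, there are a set $S'\subset(X,2X]\cap\N$ and weights $u:S'\to[0,X^{-1+2/m}]$ with the following properties.
\begin{enumerate}
\item[(i)] $f$ is constant on $[X,mX]$.
\item[(ii)] For $n\in S'$ we have $n\equiv1\pmod{m!}$, and the word $v(n)=(\sigma_{X,J}(n+h))_{h<m}$ lies in $\Sigma^m$.
\item[(iii)] Let $\mu$ be the measure on $\Sigma^m$ obtained by placing mass $u(n)$ at $v(n)$ for each $n\in S'$. Then
\[
\Big|\int\Phi\,d\mu-\EM\Phi\Big|\leq\frac1m
\]
for every monomial $\Phi$ of level at most $\frac14$ in the variables $\xi_{j,h}$ with $j\leq m$ and $h<m$. Moreover, $\int V_h\,d\mu\leq\EM V_h+1$ for all $h<m$.
\end{enumerate}
\end{proposition}

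\begin{proof}
We take $J$ large in terms of $m$, as specified in Step~3, and then $X$ large in terms of $m$ and $J$. Put
\[
z=X^{\epsilon_{J+1}},\qquad s=\frac1{10\epsilon_{J+1}},\qquad F=f(X)-r-\sum_{j\leq J}j.
\]
Since $f$ tends to infinity, $F\geq m$ for large $X$. Let $\mathcal C$ and $Q$ be given by Lemma~\ref{lem:crt}. We choose $X$ by Lemma~\ref{lem:plateau}, with $\eta\leq1$ so small in terms of $m$ that $Q\leq X^{1/m}$. Then (i) holds. The prime factors of $Q$ are $O_m((\log X)^2)$, so they are less than $z$.

\textbf{Step 1: the sifted set.} Let $S^*$ be the set of $n\in\mathcal C\cap(X,2X]$ such that no prime $p\leq z$ with $p\nmid Q$ divides any of $n,\dots,n+m-1$. All these primes exceed $m$. Put
\[
\Pi=\prod_{p\leq z,\ p\nmid Q}\Big(1-\frac mp\Big)\gg_m(\log X)^{-m}.
\]
Let $d\leq X^{1/2}$ have no prime factor up to $z$, and fix a residue class modulo $d$. Its intersection with $\mathcal C\cap(X,2X]$ consists of the numbers $n_0+Qdt$, where $t$ runs through an interval of length $X/(Qd)\geq X^{2/5}$. Each sifting prime forbids $m$ classes of $t$. Since $z^{2s}=X^{1/5}$, Theorem~\ref{thm:FL} shows that, for large $X$, our class modulo $d$ contains
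\begin{equation}\label{eq:count}
\big(1+O_m(e^{-s})\big)\frac{X\Pi}{Qd}
\end{equation}
elements of $S^*$. The case $d=1$ gives the size of $S^*$.

Obtain $S'$ from $S^*$ by deleting those $n$ for which $p^2\mid n+h$ for some $h<m$ and some prime $z<p\leq X^{\epsilon_1}$. The number deleted is
\[
\ll_m\frac X{Qz}+X^{\epsilon_1}=o(|S^*|)\qquad(X\to\infty).
\]
For $n\in S'$ and $h<m$ we have $n+h\leq3X\leq X^2$, and
\[
g(n+h)=F+\sum_{j\leq J}N_j(n+h)+R.
\]
Here $R$ is the contribution of the primes above $X^{\epsilon_1}$, so $0\leq R\leq2/\epsilon_1=r$. Similarly, $N_j(n+h)\leq2/\epsilon_{j+1}$. Thus $\sigma_{X,J}(n+h)=(\delta,\xi)$ has $\delta-\sum_j\xi_j=R-r$ and satisfies \eqref{eq:Sigma}. This proves (ii).

\textbf{Step 2: Poisson moments.} Let $u_{j,h}\in\N_0$, for $j\leq J$ and $h<m$, satisfy $\sum u_{j,h}\epsilon_j\leq\frac12$. There are finitely many such arrays for given $m$ and $J$. The product
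\[
\prod_{j,h}\binom{N_j(n+h)}{u_{j,h}}
\]
counts the families of sets $D_{j,h}\subset\mathcal P_j$, with $|D_{j,h}|=u_{j,h}$, such that all primes in $D_{j,h}$ divide $n+h$. As $z>m$, only pairwise disjoint families occur. Each disjoint family corresponds to one residue class of $n$ modulo the product $d$ of its primes, and $d\leq X^{1/2}$.

By Mertens' theorem, $\sum_{p\in\mathcal P_j}1/p\to j$ as $X\to\infty$, while $\sum_{p>z}1/p^2\to0$. Hence the sum of $1/d$ over the disjoint families tends to $\prod j^{u_{j,h}}/u_{j,h}!$. The counts $N_j$ are bounded independently of $X$, so passing from $S^*$ to $S'$ changes averages by $o(1)$. For large $X$, \eqref{eq:count} now gives
\begin{equation}\label{eq:factorial}
\frac1{|S'|}\sum_{n\in S'}\prod_{j,h}\binom{N_j(n+h)}{u_{j,h}}
=\big(1+O_m(e^{-s})\big)\prod_{j,h}\frac{j^{u_{j,h}}}{u_{j,h}!}.
\end{equation}

Let $\E$ denote expectation for independent Poisson variables $N_{j,h}$ of means $j$. The last product in \eqref{eq:factorial} equals $\E\prod\binom{N_{j,h}}{u_{j,h}}$. A power $t^u$ is a nonnegative combination of the $\binom ti$ with $i\leq u$. So the same relative error holds for monomials in the counts.

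Given a polynomial $\Psi$ in the variables $\xi_{j,h}=N_{j,h}-j$, expand it in the variables $N_{j,h}$, which does not increase its level. Let $\Psi^\sharp$ be the result of replacing each coefficient by its absolute value. If $\Psi$ has level at most $\frac12$ and involves only $j\leq J$ and $h<m$, we conclude that
\begin{equation}\label{eq:poly}
\frac1{|S'|}\sum_{n\in S'}\Psi(v(n))=\E\Psi+O_m\big(e^{-s}\,\E\Psi^\sharp\big).
\end{equation}

\textbf{Step 3: the weights.} Define
\[
U=\prod_{h<m}\ \prod_{\kappa(h)\leq j\leq J}w_j(\xi_{j,h}),
\qquad
u(n)=\frac{U(v(n))}{|S'|}.
\]
Let $\Phi$ be one of the finitely many monomials in (iii), or one of the polynomials $\sum_{j\leq J}j\xi_{j,h}^2$ with $h<m$. By \eqref{eq:budget}, $U\Phi$ has level at most $\frac12$. By the definition of the model, $\E[U\Phi]=\EM\Phi$. So \eqref{eq:poly} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:error}
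\Big|\int\Phi\,d\mu-\EM\Phi\Big|\ll_m e^{-s}\,\|U^\sharp\|_2\,\|\Phi^\sharp\|_2,
\end{equation}
with norms taken under the Poisson law.

We have $\|\Phi^\sharp\|_2\ll_mJ^4$. By \eqref{eq:w} and Lemma~\ref{lem:w}, the factor of $U^\sharp$ indexed by $(j,h)$ is at most $3j(N_{j,h}+Kj)^{2Kj}$. Furthermore,
\[
\E(N_{j,h}+Kj)^{4Kj}\leq(4Kj)!\;\E e^{N_{j,h}+Kj}\leq\exp(O(j^2)).
\]
By independence, $\|U^\sharp\|_2\leq\exp(O_m(J^3))$. On the other hand, $s\geq e^{J^2/2}/10$. We can therefore fix $J$, independently of $X$, so large that the error in \eqref{eq:error} is at most $1/m$. On the words $v(n)$ we have $V_h=\sum_{j\leq J}j\xi_{j,h}^2$, so both parts of (iii) follow.

Finally, $U$ is bounded on $\Sigma^m$ by a constant independent of $X$, and $|S'|\geq X^{1-1/m-o(1)}$. Hence $u(n)\leq X^{-1+2/m}$ for large $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
For each $m\geq10$, take $J_m$, $X_m$, $S_m$ and $\mu_m$ from Proposition~\ref{prop:scale}, with $X_{m+1}>mX_m$. Set $a(n)=\sigma_{X_m,J_m}(n)$ if $n\in(X_m,3X_m]$ and this symbol lies in $\Sigma$. For all other $n$, set $a(n)=*$. Parts (i) and (ii) are immediate.

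The measures $\mu_m$ satisfy the hypotheses of Lemma~\ref{lem:compact} with $H=\infty$ and $\theta=\frac14$. Let $\nu$ be a resulting $\frac14$-regular limit. If $\nu[v]>0$, then $\mu_m[v]\geq\nu[v]/2$ for infinitely many $m$. By the bound on the weights, for each such $m$ at least
\[
\tfrac12\,\nu[v]\,X_m^{1-2/m}
\]
integers $y\in S_m$ satisfy $a[y,y+|v|)=v$. They are all at most $2X_m$, so $\{y\in S:a[y,y+|v|)=v\}$ is ample. This proves (iii).
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\section{Sharpness and the proof of the corollary}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Theorem~\ref{thm:main} shows that (i) implies (ii). To get (iii) from (ii), take $k=2$ and split $B$ into two infinite sets.

Now suppose that (i) fails, so that $f(n)\geq\gamma\log n$ for some $\gamma>0$ and all large $n$. Fix an integer $P$ with $\log P\geq2/\gamma$. The primes above $P$ contribute at most $\frac\gamma2\log n$ to $\Omega(n)$. Hence every large $n\in A_\Omega(f)$ is divisible by $p^i$ for some prime $p\leq P$ and some $i\geq\gamma\log n/(2P)$.

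Suppose that $B+C\subset A_\Omega(f)$ with $B$ and $C$ infinite, and fix $P+1$ elements of $B$. For each large $c\in C$, two of them, say $b\neq b'$, are such that $b+c$ and $b'+c$ use the same prime $p$. A power of $p$ with exponent at least $\gamma\log c/(2P)$ then divides $b-b'$. This is impossible for large $c$, so (iii) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:patterns}]
By Theorem~\ref{thm:main}, there are $b_1<b_2<\cdots$ such that all sums of $k$ distinct terms lie in $A$. Splitting this sequence into $k$ infinite sets proves (i).

For (ii), put $s=b_1+\dots+b_{k-1}$ and $B=\{s+b_n:n\geq k\}$. Then $B\subset A$. With $t_l=b_1+\dots+b_{k-l}-ls$, every element of $B^{\oplus l}+t_l$ is a sum of $k$ distinct terms of the sequence, and so lies in $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{EK} P.~Erd\H{o}s and M.~Kac. The Gaussian law of errors in the theory of additive number theoretic functions. \emph{Amer. J. Math.} 62 (1940), 738--742.

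\bibitem{FH} K.~Ford and H.~Halberstam. The Brun--Hooley sieve. \emph{J. Number Theory} 81 (2000), 335--350.

\bibitem{FI} J.~Friedlander and H.~Iwaniec. \emph{Opera de Cribro}. Amer. Math. Soc. Colloq. Publ. 57, 2010.

\bibitem{GGPY} D.~A. Goldston, S.~W. Graham, J.~Pintz and C.~Y. Y{\i}ld{\i}r{\i}m. Small gaps between almost primes, the parity problem, and some conjectures of Erd\H{o}s on consecutive integers. \emph{Int. Math. Res. Not.} (2011), 1439--1450.

\bibitem{Granville} A.~Granville. A note on sums of primes. \emph{Canad. Math. Bull.} 33 (1990), 452--454.

\bibitem{HB} D.~R. Heath-Brown. The divisor function at consecutive integers. \emph{Mathematika} 31 (1984), 141--149.

\bibitem{KMRR1} B.~Kra, J.~Moreira, F.~K. Richter and D.~Robertson. Infinite sumsets in sets with positive density. \emph{J. Amer. Math. Soc.} 37 (2024), 637--682.

\bibitem{KMRR2} B.~Kra, J.~Moreira, F.~K. Richter and D.~Robertson. A proof of Erd\H{o}s's $B+B+t$ conjecture. \emph{Commun. Amer. Math. Soc.} 4 (2024), 480--494.

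\bibitem{survey} B.~Kra, J.~Moreira, F.~K. Richter and D.~Robertson. Problems on infinite sumset configurations in the integers and beyond. arXiv:2311.06197.

\bibitem{KMRR3} B.~Kra, J.~Moreira, F.~K. Richter and D.~Robertson. The density finite sums theorem. Preprint, 2025.

\bibitem{LS} S.~Li and Y.~Su. Solutions to several problems on infinite sumset configurations. arXiv:2610.39637.

\bibitem{Maynard} J.~Maynard. Small gaps between primes. \emph{Ann. of Math.} 181 (2015), 383--413.

\bibitem{MRR} J.~Moreira, F.~K. Richter and D.~Robertson. A proof of a sumset conjecture of Erd\H{o}s. \emph{Ann. of Math.} 189 (2019), 605--652.

\bibitem{Radic} T.~Radi\'c. Infinite sumsets in $U^k(\Phi)$-uniform sets. Preprint, 2026.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen. Quantitative correlations and some problems on prime factors of consecutive integers. Preprint, 2025.

\bibitem{TZ} T.~Tao and T.~Ziegler. Infinite partial sumsets in the primes. \emph{J. Anal. Math.} 151 (2023), 375--389.

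\end{thebibliography}

\end{document}
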